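\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{satz}{Theorem}[section]
\newtheorem{lem}[satz]{Lemma}
\newtheorem{prop}[satz]{Proposition}
\newtheorem{kor}[satz]{Corollary}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\theoremstyle{definition}
\newtheorem{defn}[satz]{Definition}
\newtheorem{bem}[satz]{Remark}
\newtheorem{bsp}[satz]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\TS}{\mathcal{T}}
\newcommand{\CS}{\mathcal{C}}
\newcommand{\Hs}{\mathscr{H}}
\newcommand{\fX}{\mathfrak{X}}
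\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Xan}{X^{\an}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\DA}{DA}
\DeclareMathOperator{\RigDA}{RigDA}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}

\title[Poincar\'e duality in arbitrary dimension]{Poincar\'e duality for tropical Dolbeault cohomology in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jell determined which non-archimedean curves satisfy Poincar\'e duality in tropical Dolbeault cohomology.
We treat smooth proper varieties of every dimension.
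If the residue field has infinite transcendence degree, for instance if it is $\C$, then Poincar\'e duality is equivalent to finite dimensionality, and both hold exactly when the rigid analytic motive is mixed Tate.
No semistable model is needed. Given a regular strictly semistable one, the condition can be read off from the Chow groups of its strata.
For arbitrary residue fields the mixed Tate condition is equivalent to the K\"unneth formula.
When the residue field is the algebraic closure of a finite field, Poincar\'e duality for all varieties implies Beilinson's conjecture on algebraic cycles and follows from the conjectures of Beilinson and Parshin.
\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $K$, complete for a non-trivial non-archimedean absolute value, with residue field $k$.
Let $X$ be a smooth proper variety of dimension $n$ over $K$.
The real-valued forms of Chambert-Loir and Ducros \cite{CLD} on the Berkovich space $\Xan$ have $d''$-cohomology groups $\HH^{p,q}(\Xan)$, whose dimensions $h^{p,q}(\Xan)$ are the tropical Hodge numbers.
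We say that $X$ \emph{satisfies Poincar\'e duality} if these numbers are finite and all integration pairings
\begin{align*}
\HH^{p,q}(\Xan)\times \HH^{n-p,n-q}(\Xan)\to\R
\end{align*}
are perfect.
For $n=1$, P.~Jell proved that this is the case exactly when $\Pic^0(C)$ is torsion for all components $C$ of a strictly semistable reduction \cite{Jell}.
For $k=\C$ he also showed that $h^{1,1}(\Xan)$ is infinite in all other cases.
We extend these results to all dimensions.

Write $M(X)$ for the motive of $\Xan$ in Ayoub's category of rigid analytic motives with rational coefficients.
A motive is \emph{mixed Tate} if it can be built from the Tate objects $\one(p)$, $p\in\Z$, by finitely many shifts, cones and direct summands.
A \emph{universal domain} is an algebraically closed field of infinite transcendence degree over its prime field.

By a \emph{regular strictly semistable model} of $X$ we mean a proper strictly semistable scheme over the valuation ring of a complete discretely valued subfield $K_0\subset K$ with residue field $k$, whose generic fiber becomes $X$ over $K$.
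Given one, let $Y^{(j)}$ be the disjoint union of the $(j+1)$-fold intersections of components of the special fiber.
The alternating sums $\rho$ of restriction maps and $\gamma$ of push-forward maps give, for each $c\in\Z$, a complex of rational Chow groups
\begin{align}\label{BGS}
\cdots\xrightarrow{\gamma}\CH^{c-2}(Y^{(1)})\xrightarrow{\gamma}\CH^{c-1}(Y^{(0)})\xrightarrow{\gamma\rho}\CH^{c}(Y^{(0)})\xrightarrow{\rho}\CH^{c}(Y^{(1)})\xrightarrow{\rho}\cdots.
\end{align}

\begin{theointro}[Theorems \ref{main} and \ref{explicit}]\label{ThmA}
Suppose that $k$ is a universal domain. For a smooth proper variety $X$ over $K$ the following are equivalent.
\begin{enumerate}
\item $X$ satisfies Poincar\'e duality.
\item All $h^{p,q}(\Xan)$ are finite.
\item $M(X)$ is mixed Tate.
\end{enumerate}
If $X$ has a regular strictly semistable model, they are also equivalent to:
\begin{enumerate}
\item[(4)] The complexes \eqref{BGS} have finite dimensional homology.
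\end{enumerate}
\end{theointro}

In low dimension, condition (4) takes the following form.
\begin{itemize}
\item For curves it says that all components are rational, as in \cite{Jell}.
\item For surfaces it says that $\Pic^0(Y^{(0)})\to\Pic^0(Y^{(1)})$ is an isogeny and that the Albanese kernel of each component is torsion (Corollary \ref{surfaces}).
\end{itemize}

The remaining theorems make no assumption on $k$.

\begin{theointro}[Theorem \ref{main}, Proposition \ref{Betti}]\label{ThmB}
For a smooth proper variety $X$ over $K$ the following are equivalent.
\begin{enumerate}
\item $X_L$ satisfies Poincar\'e duality for every complete algebraically closed extension $L$ of $K$.
\item The K\"unneth map $\HH^{*,*}(\Xan)^{\otimes 2}\to\HH^{*,*}((X\times X)^{\an})$ is bijective.
\item $M(X)$ is mixed Tate.
\end{enumerate}
In this case $\sum_{p+q=i}h^{p,q}(\Xan)$ is the $i$-th $\ell$-adic Betti number of $X$.
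\end{theointro}

For a smooth variety $Y$ over $k$, let $\HH^{p,q}(Y)$ be the cohomology of Mikami's Gersten complex of tropical Milnor $K$-groups, recalled in \eqref{Gersten}.
We call a smooth proper $Y$ \emph{tropically pure} if rational and numerical equivalence agree on $Y$ with rational coefficients and $\HH^{p,q}(Y)=0$ for $q<p$.
A curve $C$ is tropically pure if and only if $\Pic^0(C)$ is torsion.
So the case $n=1$ of the next theorem is Jell's criterion.

\begin{theointro}[Theorem \ref{components}]\label{ThmC}
Suppose that $X$ has a strictly semistable model all of whose strata of dimension less than $n$ are tropically pure.
Then $X$ satisfies Poincar\'e duality if and only if all components of the special fiber are tropically pure.
\end{theointro}

For smooth projective varieties $Y$ over finite fields, \emph{Beilinson's conjecture} predicts that rational and numerical equivalence agree with rational coefficients, and \emph{Parshin's conjecture} predicts that the motivic cohomology $\HH^i(Y,\Q(p))$ vanishes for $i\neq2p$.

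\begin{theointro}[Theorem \ref{all}]\label{ThmD}
All smooth proper varieties over $K$ satisfy Poincar\'e duality if and only if all smooth projective varieties over $k$ are tropically pure.
This forces $k$ to be the algebraic closure of a finite field.
For such $k$ it implies Beilinson's conjecture, and it follows from the conjectures of Beilinson and Parshin, in the characteristic of $k$.
\end{theointro}

A proof of both conjectures is claimed in a recent preprint of Y.~Sun \cite[Theorem 5.5]{Sun}.
We have not verified it and do not use it.
If it is correct, Theorem \ref{ThmD} gives Poincar\'e duality for every smooth proper variety over $\C_p$.

When $k$ has finite transcendence degree, we have no criterion for an individual $X$ beyond Theorem \ref{ThmC}.
The case of curves suggests that Theorem \ref{ThmA} might hold whenever $k$ is not algebraic over a finite field.
Example \ref{Kummer} shows that this fails already for surfaces.

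\subsection{Relation with previous results}

Before \cite{Jell}, Jell and V.~Wanner had proved Poincar\'e duality for Mumford curves \cite{JW}.
W.~Gubler, Jell and J.~Rabinoff later introduced the larger class of weakly smooth forms, for which duality holds on all smooth proper curves \cite{GJR,GJR2}.
They also discuss the failure of the K\"unneth formula \cite[13.7]{GJR}.

In higher dimension, Y.~Liu related tropical Dolbeault cohomology to Milnor symbols and gave it a rational structure \cite{Liu,Liu2}.
The work closest to ours is that of R.~Mikami \cite{Mikami}.
He introduced tropical Milnor $K$-groups and proved, by way of homotopy invariance, that their Gersten complex computes the tropical cohomology of smooth varieties over trivially valued fields.
He deduced a spectral sequence for strictly semistable families over a curve.
Section \ref{sec3} adapts his ideas to non-trivially valued fields.
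The case $p=0$ of Proposition \ref{spectrum} is essentially A.~Vezzani's Berkovich realization \cite{Vez2}.

Over a universal domain, a Chow motive with finite dimensional Chow groups is a sum of Lefschetz motives \cite{Kimura}.
Lemma \ref{split} is a variant of this in the style of \cite{Vial}, and Proposition \ref{detect} follows the method of Bondarko and Sosnilo \cite{BS}.
Totaro characterized mixed Tate motives over a field by a K\"unneth property \cite{Totaro}.
The weight structure we use is due to Binda, Gallauer and Vezzani for value groups of rational rank one \cite[Proposition 4.25]{BGV}; see also \cite{Cao}.
The complex \eqref{BGS} comes from the work of Bloch, Gillet and Soul\'e \cite{BGS}.

\subsection{Notation and notions in other papers}

Our forms are those of \cite{CLD}, not the weakly smooth ones.
Motives are covariant, and motives, Chow groups and Milnor $K$-groups have rational coefficients.
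We write $T^p$ for Mikami's $K^p_T$.

\subsection{Techniques and outline of the paper}

Section \ref{sec2} collects facts on rigid analytic motives.
The main one is that $M(X)$ is an iterated extension of shifts of Chow motives over $k$.
In Section \ref{sec3} we represent tropical Dolbeault cohomology by a ring spectrum and compute it on these Chow motives.
It vanishes for $q>p$ and gives the Chow groups for $q=p$.

In Section \ref{sec4} we deduce the theorems.
The vanishing lets us recognize the lowest piece of $M(X)$ in tropical cohomology, as a cokernel of Chow groups.
If this cokernel is finite dimensional, the piece can be removed by taking the cone of a map from a Tate motive.
By induction $M(X)$ is mixed Tate, and duality then follows from the five lemma.

\section{Preliminaries}\label{sec2}

Varieties are irreducible.
We write $K^\circ$ for the valuation ring, $\Gamma=|K^\times|\otimes\Q$, $\B$ for the closed unit disc and $\U=\{|t|=1\}$ for the unit circle.

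\subsection{Tropical Dolbeault cohomology}

On a $K$-analytic space without boundary, let $\TS^p$ be the sheaf of $\Q$-vector spaces generated by the forms $d'\log|f_1|\wedge\dots\wedge d'\log|f_p|$ with $f_i$ invertible.
Then $\TS^p\otimes\R$ is the sheaf of $d''$-closed $(p,0)$-forms, and the Dolbeault complex is a fine resolution of it \cite[Section 3]{Liu2}.
For proper $X$ this gives
\begin{align}\label{Liu}
\HH^{p,q}(\Xan)=\HH^q(\Xan,\TS^p)\otimes_\Q\R,
\end{align}
and the wedge product is the cup product up to sign.
Unless stated otherwise, sheaf cohomology refers to the Berkovich topology.

\subsection{Rigid analytic motives}

The category $\RigDA(K)$ is obtained from complexes of \'etale sheaves of $\Q$-vector spaces on smooth rigid spaces by contracting $\B$ and inverting the reduced motive $\one(1)[1]$ of $\U$.
Its algebraic counterpart $\DA(k)$ is Voevodsky's category with rational coefficients \cite{CD}.
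Both are symmetric monoidal stable $\infty$-categories.
We use the following facts.

\begin{enumerate}
\item[(M1)] Motives of quasi-compact separated smooth rigid spaces are compact, and analytification is a monoidal functor \cite[Section 2]{AGV}.
So for $X$ smooth and proper of dimension $n$, the dual of $M(X)$ is $M(X)(-n)[-2n]$.

\item[(M2)] For a formal $K^\circ$-scheme $\fS$ of finite presentation there is a monoidal, colimit preserving functor $\xi_\fS\colon\DA(\fS_s)\to\RigDA(\fS_\eta)$.
It is compatible with base change and sends $M(\fU_s)$ to $M(\fU_\eta)$ for $\fU$ smooth over $\fS$ \cite[Section 3.1]{AGV}.
Let $\chi_\fS$ be its right adjoint.
If $\fS$ is the completion of a $K^\circ$-scheme, and $i,j$ are the inclusions of the special and generic fiber of that scheme, then $\chi_\fS\one=i^*j_*\one$ \cite[Theorem 3.8.1]{AGV}.
We omit the index when $\fS=\Spf K^\circ$.

\item[(M3)] The functor $\chi$ identifies $\RigDA(K)$ with the category of $\chi\one$-modules in $\DA(k)$. In particular the image of $\xi$ generates $\RigDA(K)$ \cite[Theorem 3.7.21]{AGV}.

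\item[(M4)] The twists of the $M(X)$, for $X$ smooth and projective over $K$, also generate $\RigDA(K)$ (\cite[Th\'eor\`eme 2.5.35]{Ayoub} together with \cite{Vez1}).

\item[(M5)] Chow motives form a full subcategory of compact generators of $\DA(k)$, and $\Hom(P,P'[i])=0$ for Chow motives $P,P'$ and $i>0$ \cite{CD,Bondarko}.
We put $\LL^p=\one(p)[2p]$ and $\CH_p(P)=\Hom(\LL^p,P)$.
\end{enumerate}

We also use a standard fact: a compact object of the localizing subcategory generated by a set of compact objects lies in the thick subcategory generated by that set.
Statements (M1), (M2) and the rest of this section apply as well to a complete discretely valued subfield $K_0\subset K$ with residue field $k$.

\subsection{Weights}

\begin{lem}\label{chi}
The algebra $\chi\one$ is the free commutative algebra on $\Gamma\otimes\one(-1)[-1]$, so that $\chi\one\cong\bigoplus_{j\geq0}\Lambda^j\Gamma\otimes\one(-j)[-j]$.
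The functor $\xi$ is fully faithful on Chow motives, and $\Hom(\xi P,\xi P'[i])=0$ for $i>0$.
\end{lem}

\begin{proof}
By (M2) we have $\chi\one=i^*j_*\one$.
Elements of $K^\times$ give maps $\one(-1)[-1]\to\chi\one$, so a linear section of $K^\times\otimes\Q\to\Gamma$ gives a map from the free algebra to $\chi\one$.
In the discrete case it is an isomorphism by absolute purity \cite[Theorem 14.4.1]{CD}.

In the algebraically closed case fix $\varpi$ with $0<|\varpi|<1$.
By de Jong's theorem \cite{dJ}, $K^\circ$ is a filtered union of dominated regular local rings $R$, essentially of finite type over $\Z$, in which the zero set of $\varpi$ has strict normal crossings.
By absolute purity, the direct image of $\one$ from $R[1/\varpi]$ pulls back on $\Spec k$ to the free algebra on the classes of the equations of the branches.
These classes differ from those given by our section by classes of constants in $k^\times$, and such a change is an automorphism of the free algebra.
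Passing to the colimit, where $\varinjlim R[1/\varpi]^\times/R^\times=|K^\times|$, gives the first claim.

Since $P'$ is dualizable, $\chi\xi P'=P'\otimes\chi\one$. Hence
\begin{align*}
\Hom(\xi P,\xi P'[i])=\bigoplus_{j\geq0}\Lambda^j\Gamma\otimes\Hom(P,P'\otimes\LL^{-j}[i+j]),
\end{align*}
and (M5) gives the rest.
\end{proof}

Let $\CS(K)$ be the thick subcategory generated by the $\xi P$.
For algebraically closed $K$ it consists of all compact objects, by (M3).
Let $\CS$ be either $\CS(K)$ or the category of compact objects of $\DA(k)$, and regard Chow motives as objects of $\CS$.
By \cite[Theorem 4.3.2]{Bondarko} they form the heart of a bounded weight structure.

Concretely, let $\CS_{[a,b]}$ be the closure under extensions and summands of the objects $P[j]$ with $a\leq j\leq b$.
Every object $M$ lies in some $\CS_{[a,b]}$, and then there is a triangle
\begin{align}\label{weightdec}
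P_a[a]\to M\to M_{>a}\qquad\text{with } P_a \text{ a Chow motive and } M_{>a}\in\CS_{[a+1,b]}.
\end{align}
Iterating gives a \emph{weight filtration} with graded pieces $P_j[j]$.
The connecting maps form a complex $P_b\to\dots\to P_a$, the \emph{weight complex} $t(M)$.
This defines an exact functor from $\CS$ to the homotopy category of Chow motives \cite{Bondarko,Sosnilo}.
Applying the same theorem to the subcategory of mixed Tate objects, we see that for these the $P_j$ can be chosen to be sums of the $\LL^p$.

\subsection{Strictly semistable models}

For $0<|\pi|<1$ put
\begin{align*}
\fS_r=\Spf K^\circ\langle t_0,\dots,t_r\rangle/(t_0\cdots t_r-\pi).
\end{align*}
A formal scheme $\fX$ is \emph{strictly semistable} if it is Zariski locally smooth over some $\fS_r$.
A \emph{stratum} is a connected component of an intersection of irreducible components of $\fX_s$.
Removing from a stratum $D$ all smaller ones leaves the \emph{open stratum} $D^\circ$.
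Along an open stratum of codimension $r$ there are charts to $\fS_r$, and the ideals $(t_0),\dots,(t_r)$ and $(\pi)$ do not depend on the chart.
This is clear for base changes of regular models. In general it follows from the description of the units on the generic fiber of a chart in \cite[Proposition 2.11]{Gubler}.

\begin{lem}\label{strata}
Let $\fX$ be proper and strictly semistable of relative dimension $n$, and let $Y_a$ be the components of $\fX_s$.
The cones of both maps
\begin{align*}
M(\fX_\eta)\leftarrow\bigoplus_a\xi M(Y_a^\circ)\to\bigoplus_a\xi M(Y_a)
\end{align*}
lie in the thick subcategory generated by the twists of the $\xi M(D)$, where $D$ runs through the strata of dimension less than $n$.
\end{lem}

\begin{proof}
We first show that $M(\fS_{r,\eta})$ is mixed Tate.
With $W=\fS_{r-1,\eta}$ and $f=\pi/(t_1\cdots t_{r-1})$, we have $\fS_{r,\eta}=\{|f|\leq|t|\leq1\}\subset W\times\B$.
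The inclusion of $\{|t|\leq|f|\}\cong W\times\B$ into $W\times\B$ is an isomorphism on motives.
By Mayer--Vietoris, so is the inclusion of $\{|t|=|f|\}\cong W\times\U$ into $\fS_{r,\eta}$.
Thus $M(\fS_{r,\eta})\cong M(\U^r)$.

For a closed subset $Z$ of the special fiber of a formal scheme $\fU$, let $M_Z(\fU)$ be the cone of $M((\fU\setminus Z)_\eta)\to M(\fU_\eta)$.
The space $(\fS_r\setminus0)_\eta$ is covered by the sets $\{|t_i|=1\}$, whose non-empty intersections have the form $\U^j\times\fS_{r-j,\eta}$.
So $M_0(\fS_r)$ is mixed Tate.

Next let $\fP\to\fS_r$ be smooth, with fiber $Z$ over the origin $i\colon0\to\fS_{r,s}$.
By localization, the cone of $M(\fP_s\setminus Z)\to M(\fP_s)$ in $\DA(\fS_{r,s})$ is $i_*M(Z)$.
This is the tensor product of $i_*\one$ with the constant motive $M(Z)$.
Applying $\xi_{\fS_r}$ and forgetting the smooth base $\fS_{r,\eta}$, we get
\begin{align}\label{local}
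M_Z(\fP)\cong M_0(\fS_r)\otimes\xi M(Z).
\end{align}

Now remove the open strata of dimension less than $n$ from $\fX$ one at a time, in order of increasing dimension.
By excision, each step contributes a cone $M_{D^\circ}(\fU)$, where $\fU$ is a neighborhood of $D^\circ$ on which the ideals $(t_i)$ are globally defined.
The systems of generators of these ideals with product $\pi$ form a Zariski locally trivial torsor $\fP\to\fU$ under the formal torus of rank $r$, and $\fP$ is smooth over $\fS_r$.
We apply \eqref{local} to the terms of the \v{C}ech nerve of $\fP\to\fU$.
Each fiber $Z$ that occurs is a torsor over $D^\circ$ under a split torus, so $M(Z)$ is built from twists of $M(D^\circ)$.
By descent and compactness, $M_{D^\circ}(\fU)$ lies in the thick subcategory generated by the twists of $\xi M(D^\circ)$.

Finally, for every stratum $D$, the Gysin triangles show that the cone of $M(D^\circ)\to M(D)$ is built from twists of motives of smaller strata.
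Both claims follow.
\end{proof}

\section{Tropical symbols, rigid analytic motives and Chow groups}\label{sec3}

From now on $K$ is again algebraically closed.

\subsection{Stalks of $\TS^p$}

\begin{defn}
Let $L$ be a real-valued extension of $K$.
Let $V(L)$ be the set of valuations $w$ obtained by composing the valuation of $L$ with a valuation of its residue field that is trivial on $k$.
Put $\Gamma_w=(w(L^\times)/w(K^\times))\otimes\Q$, and let $T^p(L)$ be the image of
\begin{align*}
\Lambda^p(L^\times\otimes\Q)\to\prod_{w\in V(L)}\Lambda^p\Gamma_w .
\end{align*}
We write $\{f_1,\dots,f_p\}$ for the image of $f_1\wedge\dots\wedge f_p$, and put $T^p=0$ for $p<0$.
For an extension $F$ of $k$ we define $T^p(F)$ in the same way, using all valuations of $F$ that are trivial on $k$.
\end{defn}

\begin{lem}\label{T}
\begin{enumerate}
\item $T^p(L)$ is a quotient of the Milnor $K$-group $K^M_p(L)$. A symbol vanishes if one of its entries $f$ lies in $K^\times$ or satisfies $|f-1|<1$.
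\item For every valued extension $L'/L$, the map $T^p(L)\to T^p(L')$ is injective.
\item If $L$ is complete and $L'/L$ is finite Galois with group $G$, then $T^p(L)=T^p(L')^G$.
\end{enumerate}
\end{lem}

\begin{proof}
One of $w(f)$, $w(1-f)$ and $w(f)-w(1-f)$ is zero, which gives the Steinberg relation. The rest of (1) is clear.
Every $w\in V(L)$ extends to some $w'\in V(L')$, and $\Gamma_w\subset\Gamma_{w'}$. This gives (2).
By the norm map, $K_p^M(L)=K_p^M(L')^G$.
Taking invariants is exact on $\Q$-vector spaces, so (3) follows from (1) and (2).
\end{proof}

\begin{lem}\label{stalk}
Let $f_1,\dots,f_r$ be invertible functions on a $K$-analytic space without boundary, let $x$ be a point, and let $\omega\in\Lambda^p\Q^r$.
The form $\omega(d'\log|f|)$ vanishes near $x$ if and only if the symbol $\omega(f(x))$ vanishes in $T^p(\Hs(x))$.
\end{lem}

\begin{proof}
Let $W$ run through the strictly affinoid neighborhoods of $x$, and let $W^{\ad}$ be the associated adic spaces.
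As $x$ is an inner point of $W$, the reductions at $x$ of power-bounded functions on $W$ lie in $k$ \cite[Section 2.5]{Berkovich}.
Therefore $\bigcap_WW^{\ad}=V(\Hs(x))$.

The image of $W$ under $\trop=\log|f|$ is a finite union of polytopes $\sigma$ with rational slopes and constants in $\log|K^\times|$.
Let $W_\sigma\subset W$ be the preimage of $\sigma$, and let $\sigma^\perp\subset\Q^r$ be the space of linear forms that are constant on $\sigma$.
The form vanishes on $W$ exactly when $\omega$ maps to zero in every $\Lambda^p(\Q^r/\sigma^\perp)$.

Suppose this holds for some $W$.
Each $w\in V(\Hs(x))$ lies in some $W_\sigma^{\ad}$.
Then the map $\Q^r\to\Gamma_w$, $m\mapsto w(f^m)$, kills $\sigma^\perp$, and so its exterior power kills $\omega$.

Suppose conversely that the form does not vanish near $x$.
By a theorem of Ducros \cite[Section 3]{Ducros}, the germ of $\trop(W)$ at $\trop(x)$ is independent of $W$ once $W$ is small.
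Hence there is a polytope $\sigma\ni\trop(x)$ on which $\omega$ is non-zero, such that every $\trop(W)$ contains a neighborhood of $\trop(x)$ in $\sigma$.
Consider the conditions
\begin{align*}
w\in W_\sigma^{\ad}\ \text{ for all small }W,\qquad w(f^m)\neq w(c)\ \text{ for } m\in\Z^r\setminus\sigma^\perp,\ c\in K^\times.
\end{align*}
Each of them is constructible.
Any finitely many are satisfied by a Berkovich point, since $\trop(W)\cap\sigma$ is not covered by finitely many hyperplanes that do not contain $\sigma$.
The constructible topology is compact, so some $w$ satisfies them all.
Then $w\in V(\Hs(x))$, and $\Q^r/\sigma^\perp\to\Gamma_w$ is injective.
Thus $\omega(f(x))\neq0$.
\end{proof}

Now let $U$ be a good analytic space over a complete extension of $K$, possibly with boundary.
For invertible functions $f_i$ on $U$, the set of $x$ with $\omega(f(x))=0$ is open.
Indeed, by Lemma \ref{T} (2) it is the preimage of the corresponding subset of $(\G_{m,K}^r)^{\an}$, which is open by Lemma \ref{stalk}.

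\begin{defn}
We define $\TS^p$ on $U$ as the quotient of $\Lambda^p(\mathcal O^\times\otimes\Q)$ by the subsheaf of sections that vanish in all $T^p(\Hs(x))$.
\end{defn}

By this openness, and because the image of $\mathcal O_x$ is dense in $\Hs(x)$, we have
\begin{align}\label{stalkformula}
\TS^p_x=T^p(\Hs(x)).
\end{align}
By Lemma \ref{stalk}, on $K$-analytic spaces without boundary this is the sheaf in \eqref{Liu}.

\subsection{Relation between $\TS^p$ and rigid analytic motives}

\begin{lem}\label{descent}
The presheaf $U\mapsto\TS^p(U)$ on smooth strictly affinoid spaces is a sheaf for the rigid \'etale topology, and its \'etale cohomology on $U$ is $\HH^q(U,\TS^p)$.
The latter also holds for $U=\Xan$ with $X$ smooth and proper.
\end{lem}

\begin{proof}
Let $g_\bullet\colon U_\bullet\to U$ be the \v{C}ech nerve of a rigid \'etale cover of affinoids.
The $g_j$ are maps of compact Hausdorff spaces with finite fibers, so they have no higher direct images.
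By \eqref{stalkformula}, the stalk at $x$ of $\TS^p\to g_{\bullet*}\TS^p$ is the augmented \v{C}ech complex of $T^p$ for a finite \'etale cover of $\Spec\Hs(x)$.
It is exact by Lemma \ref{T} (3) and the vanishing of higher Galois cohomology of $\Q$-vector spaces.

So $U\mapsto R\Gamma(U,\TS^p)$ satisfies \'etale descent.
Its higher cohomology classes vanish on suitable finite affinoid covers, so it computes the \'etale cohomology of its $\HH^0$.
For $\Xan$, use Mayer--Vietoris for a finite affinoid cover.
\end{proof}

\begin{lem}\label{disc}
For a smooth strictly affinoid $U$ the natural maps give isomorphisms
\begin{align*}
\HH^q(U\times\B,\TS^p)&\cong\HH^q(U,\TS^p),\\
\HH^q(U\times\U,\TS^p)&\cong\HH^q(U,\TS^p)\oplus\HH^q(U,\TS^{p-1}),
\end{align*}
where the last summand is embedded by multiplication with $\{t\}$.
\end{lem}

\begin{proof}
By proper base change for compact spaces and \eqref{stalkformula}, it suffices to treat the fibers $\B_L$ and $\U_L$, where $L=\Hs(x)$ and $x\in U$.
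By Lemma \ref{T}, the cohomology over $L$ is the space of invariants in the cohomology over a finite Galois extension, and the cohomology over the completed algebraic closure is the colimit over these extensions.
So we may assume that $L$ is algebraically closed.

Let $\TS^1_{/L}$ be the sheaf $\TS^1$ formed with $L$ as ground field.
We claim that on the affine line over $L$, multiplication of symbols gives an isomorphism
\begin{align}\label{line}
\TS^1_{/L}\otimes T^{p-1}(L)\longrightarrow\TS^p/T^p(L).
\end{align}
We check this at a point $y$.
The source has stalk $T^1_{/L}(\Hs(y))\otimes T^{p-1}(L)$, and $T^1_{/L}(\Hs(y))$ is the quotient of $\Hs(y)^\times\otimes\Q$ by $L^\times$ and the elements $f$ with $|f-1|<1$.
So the map is well defined.
By density, the algebra $T^*(\Hs(y))$ is generated over $T^*(L)$ by symbols $\{t-a\}$ with $a\in L$.
For $a\neq b$, the Steinberg relation for $\frac{t-a}{b-a}+\frac{t-b}{a-b}=1$ expresses $\{t-a,t-b\}$ through symbols with at most one non-constant entry.
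This proves surjectivity.

If $y$ is of type I or IV, the source is zero.
If $y$ is of type III, then $T^1_{/L}(\Hs(y))$ is spanned by a single $\{t-a\}$, and every $w\in V(L)$ has an extension $w'$ with
\begin{align}\label{sum}
\Gamma_{w'}=\Gamma_w\oplus\Q\,w'(t-a).
\end{align}
If $y$ is of type II, we may take it to be the Gauss point.
The $\{t-a\}$, with $a$ running through representatives of the residue field $\widetilde L$, then form a basis.
Given $a$ and $w$, compose the order of vanishing at $\widetilde a$ on $\widetilde L(\widetilde t)$ with the valuation of $\widetilde L$ defining $w$.
The resulting $w'$ satisfies \eqref{sum}, and $w'(t-b)\in\Gamma_w$ for the other representatives $b$.
In both cases a relation $\sum_a\{t-a\}\beta_a\in T^p(L)$ therefore forces $w(\beta_a)=0$ for all $a$ and $w$.
This proves that \eqref{line} is injective.

On an open disc $\HH^{1,0}=\HH^{1,1}=0$.
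On an open annulus $\HH^{1,1}=0$, and $\HH^{1,0}$ is the line spanned by $d'\log|t|$ \cite[Theorem 5.7]{JW}.
Passing to the limit over neighborhoods, we find that $\TS^1_{/L}$ has no cohomology on $\B_L$, and has cohomology $\Q\{t\}$ in degree zero on $\U_L$.
As both spaces are contractible, \eqref{line} gives the lemma.
\end{proof}

\begin{prop}\label{spectrum}
There is a commutative ring object $E$ in the homotopy category of $\RigDA(K)$ such that
\begin{align*}
\Hom(M(U),E(p)[p+q])=\HH^q(U,\TS^p)
\end{align*}
for all $p,q\in\Z$ and all $U$ as in Lemma \ref{descent}. This is compatible with products up to sign.
If $L$ is a complete algebraically closed extension of $K$, there is a ring map from the base change of $E$ to the corresponding object over $L$.
\end{prop}

\begin{proof}
Let the symmetric group act on the \'etale sheaf $\TS^p$ by the sign.
The product of symbols makes $(\TS^p)_{p\geq0}$ a commutative monoid in symmetric sequences.
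The section $\{t\}\in\TS^1(\U)$ vanishes at $1$, so it turns this monoid into a commutative symmetric ring spectrum $E$ with respect to $\one(1)[1]$.
By Lemmas \ref{descent} and \ref{disc}, each level is $\B$-local and $E$ is an $\Omega$-spectrum.
This gives the formula for $p\geq0$.
For $p<0$ both sides vanish, by the case $p=0$ of Lemma \ref{disc}.
The last map is adjoint to the one given by pulling back symbols along $U_L\to U$.
\end{proof}

\begin{defn}
For $M\in\CS(K)$ we put
\begin{align*}
\HH^{p,q}(M)=\Hom(M,E(p)[p+q]),\qquad \HH_{p,q}(M)=\Hom(\one(p)[p+q],M\otimes E).
\end{align*}
\end{defn}

Since $\HH^{*,*}(\one)$ is $\Q$, placed in bidegree $(0,0)$, the product of $E$ gives pairings
\begin{align}\label{pairing}
\HH_{p,q}(M)\times\HH^{p,q}(M)\to\Q.
\end{align}

\subsection{Relation between $\HH^{p,q}$ and Chow groups}

\begin{prop}\label{Chow}
Let $Y$ be smooth over $k$.
Then $\HH^{p,q}(Y):=\HH^{p,q}(\xi M(Y))$ is the $q$-th cohomology of the complex
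\begin{align}\label{Gersten}
\bigoplus_{\codim y=0}T^p(k(y))\to\bigoplus_{\codim y=1}T^{p-1}(k(y))\to\dots\to\bigoplus_{\codim y=p}T^0(k(y)),
\end{align}
whose differentials are induced by the tame symbols.
For a Chow motive $P$, the unit of $E$ gives isomorphisms $\CH^p(P)\cong\HH^{p,p}(\xi P)$ and $\CH_p(P)\cong\HH_{p,p}(\xi P)$.
Moreover $\HH^{p,q}(\xi P)=0$ for $q>p$, and $\HH_{p,q}(\xi P)=0$ for $q<p$.
\end{prop}

\begin{proof}
Let $F$ be the function field of a smooth affine $k$-variety $Z$, and choose a smooth formal lift of $Z$.
The non-empty affine open subsets $Z'\subset Z$ give affinoid domains in the generic fiber.
Their intersection is a single point $x$, and $\Hs(x)$ has residue field $F$ and value group $|K^\times|$.
By compactness and \eqref{stalkformula}, the colimit of the groups $\HH^{p,q}(Z')$ is $T^p(\Hs(x))=T^p(F)$ for $q=0$, and zero otherwise.

Thus the coniveau spectral sequence \cite{Deglise} for the object $\chi E$ of $\DA(k)$ has a single non-zero row, with the terms \eqref{Gersten}.
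The unit $\one\to\chi E$ maps the Gersten complex of Milnor $K$-theory to this row.
On each field this map is multiplicative, and in degree one it sends $f$ to $\{f\}$, because $\xi$ takes $M(\G_m)$ to $M(\U)$.
Up to sign it is therefore the natural surjection, which identifies the differentials.

We have $T^0(F)=\Q$ and $T^1(F)=(F^\times/k^\times)\otimes\Q$.
So the cohomology of \eqref{Gersten} is $\CH^p(Y)$ in degree $p$ and vanishes in higher degrees.
The statements on $P$ follow by taking twists, summands and duals.
\end{proof}

\section{Poincar\'e duality and finite dimensionality}\label{sec4}

In this section $X$ is a smooth proper variety of dimension $n$ over $K$.

\subsection{Poincar\'e duality for motives}

We say that $M\in\CS(K)$ \emph{satisfies duality} if, for all $p,q\in\Z$, \eqref{pairing} is a perfect pairing of finite dimensional spaces.

\begin{lem}\label{duality}
\begin{enumerate}
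\item The objects that satisfy duality form a thick subcategory. It is stable under twists and contains all mixed Tate motives.
\item $X$ satisfies Poincar\'e duality if and only if $M(X)$ satisfies duality.
\item A smooth proper $k$-variety $Y$ is tropically pure if and only if $\xi M(Y)$ satisfies duality.
\end{enumerate}
\end{lem}

\begin{proof}
The maps $\HH_{p,q}(M)\to\HH^{p,q}(M)^*$ form, up to sign, a morphism of homological functors, and they are bijective for $M=\one$.
Twisting only shifts the indices. So (1) follows from the five lemma.

By (M1) we have $\HH_{p,q}(M(X))=\HH^{n-p,n-q}(M(X))$.
Under this identification \eqref{pairing} is, up to sign, the cup product followed by
\begin{align*}
\tr\colon\HH^{n,n}(M(X))=\HH_{0,0}(M(X))\to\HH_{0,0}(\one)=\Q.
\end{align*}
This map is non-zero, as a $K$-point of $X$ splits it. Integration is non-zero on $\HH^{n,n}(\Xan)$ as well.
Either condition in (2) implies $h^{n,n}(\Xan)=h^{0,0}(\Xan)=1$, and then the two functionals are proportional.
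Now (2) follows from \eqref{Liu}.

For $q\neq p$, one of $\HH^{p,q}(Y)$ and $\HH_{p,q}(\xi M(Y))=\HH^{\dim Y-p,\dim Y-q}(Y)$ is zero by Proposition \ref{Chow}.
So duality off the diagonal means that $\HH^{p,q}(Y)=0$ for all $q<p$.
For $q=p$, \eqref{pairing} is the intersection pairing.
Cycles modulo numerical equivalence form a finite dimensional space, so this gives (3).
\end{proof}

\subsection{From finite dimensionality to Poincar\'e duality}

Let $\Omega$ be a universal domain containing $k$.

\begin{lem}\label{split}
Let $d\colon P'\to P$ be a morphism of Chow motives over $k$ such that $\CH_*(P'_\Omega)\to\CH_*(P_\Omega)$ has finite dimensional cokernel.
Then there are a finite sum $S$ of motives $\LL^p$ and a morphism $u\colon S\to P$ such that $(d,u)\colon P'\oplus S\to P$ has a section.
\end{lem}

\begin{proof}
Over $\Omega$, choose $u$ such that $e=(d,u)$ is surjective on Chow groups, and write $Q=P'\oplus S$.
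The motives and $e$ are defined over an algebraically closed subfield $k_0\subset\Omega$ of finite transcendence degree, over which we now work.
Every finitely generated extension $F$ of $k_0$ embeds into $\Omega$.
The cokernel of $e$ on Chow groups over $F$ injects into the one over $\Omega$: for algebraic extensions use the norm, and over an algebraically closed field use specialization.
So $e$ is surjective on Chow groups over every such $F$.

By the localization sequence and noetherian induction, $\CH_*(Q\times Z)\to\CH_*(P\times Z)$ is then surjective for every $k_0$-scheme $Z$ of finite type.
Take for $Z$ a smooth projective scheme such that $P$ is a summand of a twist of $M(Z)$.
We find that $\Hom(P,Q)\to\Hom(P,P)$ is surjective.
Thus $\mathrm{id}_P=ds+us'$ over $\Omega$, for suitable $s$ and $s'$.
Spreading out $u,s,s'$ over a smooth $k$-variety and restricting to a $k$-point gives such an identity over $k$.
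\end{proof}

\begin{prop}\label{detect}
Let $\CS$ be $\CS(K)$, $\CS(K_0)$ or the category of compact objects of $\DA(k)$.
Let $h_p$, $p\in\Z$, be homological functors from $\CS$ to $\Q$-vector spaces with the following properties.
\begin{enumerate}
\item For Chow motives $P$ we have $h_p(P)=\CH_p(P_\Omega)$ functorially, and $h_p(P[i])=0$ for $i>0$.
\item All $h_p(\LL^a[i])$ are finite dimensional.
\end{enumerate}
Then $M\in\CS$ is mixed Tate if and only if all $h_p(M[i])$ are finite dimensional.
\end{prop}

\begin{proof}
One direction follows from (2).
For the other we may assume $M\in\CS_{[0,b]}$, and we use induction on $b$.
If $b=0$, then $M$ is a Chow motive.
Its Chow groups vanish in all but finitely many degrees, so Lemma \ref{split} with $P'=0$ shows that $M$ is a summand of a sum of motives $\LL^p$.

Let $b\geq1$, and let $d\colon P_1\to P_0$ be the end of the weight complex.
The $h_p$ vanish on $\CS_{[1,b]}$.
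Applying this to the triangles \eqref{weightdec} for $M$ and for $M_{>0}[-1]$, we obtain exact sequences
\begin{align*}
\CH_p(P_{1,\Omega})\xrightarrow{d}\CH_p(P_{0,\Omega})\to h_p(M)\to0.
\end{align*}
So Lemma \ref{split} gives $u\colon S\to P_0$ with $\mathrm{id}_{P_0}=ds+us'$.
Let $M'\in\CS_{[0,b]}$ be the cone of $S\to P_0\to M$.
The map $P_0\to M\to M'$ becomes zero when composed with $d$ and when composed with $u$. Hence it is zero.

For any Chow motive $P$, both maps
\begin{align*}
\Hom(P,P_0)\to\Hom(P,M)\to\Hom(P,M')
\end{align*}
are surjective, because $\Hom(P,M_{>0})=\Hom(P,S[1])=0$.
Therefore $\Hom(P,M')=0$.
In particular the first map of \eqref{weightdec} for $M'$ vanishes, so $M'$ is a summand of an object of $\CS_{[1,b]}$.
By (2), all $h_p(M'[i])$ are finite dimensional.
By induction $M'[-1]$ is mixed Tate, and hence so is $M$.
\end{proof}

The next theorem contains the equivalence of (1)--(3) in Theorem \ref{ThmA}, which is the case $L=K$.
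It also gives the equivalences in Theorem \ref{ThmB}, since mixed Tate motives stay mixed Tate under base change.

\begin{satz}\label{main}
Let $L$ be a complete algebraically closed extension of $K$ whose residue field $\Omega$ is a universal domain. The following are equivalent.
\begin{enumerate}
\item $X_L$ satisfies Poincar\'e duality.
\item All $h^{p,q}(X_L^{\an})$ are finite.
\item $M(X)$ is mixed Tate.
\item The K\"unneth map for $X\times X$ over $K$ is bijective.
\end{enumerate}
They imply that $X$ satisfies Poincar\'e duality.
\end{satz}

\begin{proof}
By Lemma \ref{duality}, (3) implies Poincar\'e duality for $X$ and for $X_L$. Clearly (1) implies (2).

Assume (2), and put $h_p(M)=\HH_{p,p}(M_L)$ for $M\in\CS(K)$.
By Proposition \ref{Chow} over $L$, these functors satisfy the hypotheses of Proposition \ref{detect}.
We have $h_p(M(X)[i])=\HH^{n-p,n-p+i}(M(X_L))$, which is finite dimensional. This gives (3).

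The map $\HH^{*,*}(M)\otimes\HH^{*,*}(M')\to\HH^{*,*}(M\otimes M')$ is bijective for $M=\one(p)$, hence for all mixed Tate $M$.
So (3) implies (4).

Assume (4) and write $M=M(X)$.
The unit of $E$ defines an element $\eta$ of $\Hom(M,M\otimes E)=\HH^{n,n}(M\otimes M)$.
By (4) it is a finite sum of products $a_i\cdot b_i$ with $a_i\in\HH_{p_i,q_i}(M)$ and $b_i\in\HH^{p_i,q_i}(M)$.
By the last part of Proposition \ref{spectrum}, this decomposition persists over $L$.
Any class $x\in\HH^{p,q}(M_L)$ is the composite of $\eta$, $x\otimes\mathrm{id}$ and the product of the spectrum.
Hence $x=\sum_i\pm\langle a_i,x\rangle b_i$.
So the $b_i$ span $\HH^{*,*}(M_L)$, and (2) holds.
\end{proof}

\begin{prop}\label{Betti}
If $M(X)$ is mixed Tate and $\ell$ is invertible in $k$, then
\begin{align*}
\sum_{p+q=i}h^{p,q}(\Xan)=\dim\HH^i_{\text{\rm\'et}}(X,\Q_\ell).
\end{align*}
\end{prop}

\begin{proof}
Choose a weight filtration of $M=M(X)$ in which all $P_j$ are sums of motives $\LL^p$.
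Then $\HH_{p,q}(P_j)=0$ for $q\neq p$, so $\HH_{p,p+j}(M)$ is the $j$-th homology of $\CH_p(P_\bullet)$.
Let $R$ be the $\ell$-adic realization (\cite{BV}, \cite[Section 2.10]{AGV}).
It is monoidal, $R(M)$ computes the \'etale homology of $X$, and $R\xi$ is the $\ell$-adic realization $R_k$ over $k$.
The filtration gives a spectral sequence converging to the homology of $R(M)$.
Its second page consists of the spaces $\HH_{p,q}(M)\otimes\Q_\ell(p)$ in total degree $p+q$, and all later differentials change $p$.
It remains to show that they vanish.

We argue as in \cite{BGV}.
By (M3) and Lemma \ref{chi}, a monoidal colimit preserving extension of $R_k$ to $\RigDA(K)$ is determined by a map $\Gamma\otimes\Q_\ell(-1)[-1]\to\Q_\ell$, and every such map is zero.
So $R\cong R_k\Psi$, where $\Psi$ is extension of scalars along the augmentation $\chi\one\to\one$.
The motive $\Psi M$ and its filtration are defined over a finitely generated subfield of $k$.
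The Galois group of this field acts on the spectral sequence, and it acts on the $\Q_\ell(p)$ by distinct characters.
Hence the differentials vanish.
\end{proof}

\begin{bem}
The varieties in Theorem \ref{ThmB} are closed under products.
They include the totally degenerate abelian varieties $A$.
Indeed, the terms of the \v{C}ech nerve of the uniformization $(\G_m^n)^{\an}\to A^{\an}$ are disjoint unions of tori, and $M(A)$ is compact.
By Lemma \ref{strata} they also include all varieties with a strictly semistable model whose strata have Tate motives.
\end{bem}

\subsection{Criteria on the special fiber}

\begin{satz}\label{explicit}
Let $k$ be a universal domain and let $\mathcal X$ be a regular strictly semistable model of $X$.
Then $M(X)$ is mixed Tate if and only if the complexes \eqref{BGS} have finite dimensional homology.
\end{satz}

\begin{proof}
Proposition \ref{detect} applies to the functors $h_p(M)=\HH_0(\CH_p(t(M)))$.
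So in each of the three categories considered there, an object is mixed Tate if and only if the Chow groups of its weight complex have finite dimensional homology.

Let $M_0\in\RigDA(K_0)$ be the dual of the motive of the generic fiber of $\mathcal X$.
It lies in $\CS(K_0)$ by Lemma \ref{strata}.
Base change to $K$ commutes with $\xi$, so it does not alter weight complexes.
Thus $M(X)$ is mixed Tate if and only if $M_0$ is.

Let $\xi$ and $\chi$ now refer to $K_0$, and put $N=\chi M_0$.
If $M_0$ is mixed Tate, then so is $N$, since $\chi\one=\one\oplus\one(-1)[-1]$.
Conversely, let $N$ be mixed Tate.
Then so are the terms $(\xi\chi)^{j+1}M_0=\xi(N\otimes(\chi\one)^{\otimes j})$ of the bar construction.
Their colimit is $M_0$, because $\chi$ preserves colimits and is conservative on the localizing subcategory generated by the image of $\xi$.
Being compact, $M_0$ is mixed Tate.

It remains to compute $t(N)$.
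Let $s$ be the structure map of the special fiber, and let $i,j$ be the inclusions of the two fibers into $\mathcal X$.
By (M2) we have $N=s_*i^*j_*\one$, so there is a triangle
\begin{align*}
s_*i^!\one\to s_*\one\to N.
\end{align*}
By descent for the closed cover by the components, $t(s_*\one)$ has the term $M(Y^{(m)})^\vee$ in homological degree $-m$, with differential $\rho$.
By the dual descent statement and absolute purity, $t(s_*i^!\one)$ has the term $M(Y^{(m)})^\vee\otimes\LL^{-m-1}$ in degree $m$, with differential $\gamma$.
A morphism between these two complexes is given by its component in degree zero.
Here that component is the Gysin map from $Y^{(0)}$ to $\mathcal X$, followed by restriction to $Y^{(0)}$.

Between distinct components $Y_a$ and $Y_b$ it is the correspondence $Y_a\cap Y_b$.
On $Y_a$ itself it is multiplication by $c_1(\mathcal O(Y_a))=-\sum_{b\neq a}[Y_a\cap Y_b]$.
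So it equals $-\gamma\rho$.
Up to signs, the Chow groups of $t(N)$ therefore form the complexes \eqref{BGS}.
\end{proof}

\begin{kor}\label{surfaces}
In the situation of Theorem \ref{explicit}, let $X$ be a surface.
Then $X$ satisfies Poincar\'e duality if and only if both of the following hold.
\begin{enumerate}
\item The map $\rho\colon\Pic^0(Y^{(0)})\to\Pic^0(Y^{(1)})$ of Picard varieties is an isogeny.
\item The Albanese kernel of every component is torsion.
\end{enumerate}
\end{kor}

\begin{proof}
We neglect finite dimensional spaces, so only $c=1,2,3$ matter.
The points of a non-zero abelian variety over $k$ have infinite rank \cite[Theorem 10.1]{FJ}.
Hence the homology for $c=1$ is finite dimensional exactly when (1) holds.
In that case the dual map $\gamma\colon\Pic^0(Y^{(1)})\to\Alb(Y^{(0)})$ is an isogeny too.
The homology for $c=2$ and for $c=3$ is then the sum of the rational Albanese kernels.

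Each of these is the total Chow group of the transcendental motive of the component \cite{KMP}.
If it is finite dimensional, that motive is a sum of motives $\LL^p$ by Lemma \ref{split}.
Such a sum carries no non-zero numerically trivial cycles, so the kernel vanishes.
\end{proof}

For $k=\C$, condition (2) implies by Mumford's theorem that all components have geometric genus zero.
The converse is Bloch's conjecture, of which a proof has been announced in \cite{OpenAI}.

\begin{satz}\label{components}
Let $k$ be arbitrary. Suppose that $X$ has a strictly semistable model whose strata of dimension less than $n$ are tropically pure.
Then $X$ satisfies Poincar\'e duality if and only if all components $Y_a$ of the special fiber are tropically pure.
\end{satz}

\begin{proof}
By Lemma \ref{duality}, the two cones in Lemma \ref{strata} satisfy duality.
So $M(X)$ satisfies duality if and only if every $\xi M(Y_a)$ does.
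We conclude by Lemma \ref{duality} (2) and (3).
\end{proof}

\subsection{Small residue fields and the conjectures of Beilinson and Parshin}

\begin{satz}\label{all}
The following are equivalent.
\begin{enumerate}
\item All smooth proper varieties over $K$ satisfy Poincar\'e duality.
\item All smooth projective varieties over $k$ are tropically pure.
\end{enumerate}
They imply that $k$ is the algebraic closure of a finite field and that Beilinson's conjecture holds over its finite subfields.
For such $k$ they follow from the conjectures of Beilinson and Parshin over these subfields.
\end{satz}

\begin{proof}
By Lemma \ref{duality}, each of the two statements says that all objects of $\CS(K)$ satisfy duality. For (1) this uses (M4), and for (2) it uses (M3).
If $k$ is not algebraic over a finite field, elliptic curves over $k$ have points of infinite order \cite[Theorem 10.1]{FJ}, so (2) fails.
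Otherwise (2) includes Beilinson's conjecture over $k$, which descends to finite subfields by the norm argument.

Now assume Parshin's conjecture.
Then $\HH^i(F,\Q(p))=0$ for $i\neq p$ and all fields $F$ over $k$ \cite[Theorem 3.4]{Geisser}.
So for smooth projective $Y$, the Gersten complex of $K^M_p$ has cohomology $\HH^{p+q}(Y,\Q(p))$ in degree $q$, and this vanishes for $q\neq p$.
Together with Beilinson's conjecture this gives (2), once we know that $K^M_p(F)\to T^p(F)$ is injective for all function fields $F$ over $k$.

We prove this by induction on $p$, the case $p=0$ being clear.
Finite field extensions are injective on $K^M_p$, so by \cite{dJ} we may assume $F=k(Y)$ with $Y$ smooth and projective.
By induction, an element of the kernel has vanishing tame symbols.
It therefore lies in $\HH^p(Y,\Q(p))=0$.
\end{proof}

\begin{bsp}\label{Kummer}
Let $\F$ be the algebraic closure of a finite field of odd characteristic, and let $k$ be the algebraic closure of $\F(t)$.
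Let $C$ be an ordinary elliptic curve over $\F$, and let $Y$ be the Kummer surface of $C\times C$.
Lifting $C_k$ to $K^\circ$ gives a surface $X$ over $K$ with good reduction $Y_k$.
We claim that $X$ satisfies Poincar\'e duality, although $M(X)$ is not mixed Tate.

The motive of $Y$ is the sum of motives $\LL^p$ and of the transcendental part $P\neq0$ of $M(C\times C)$ \cite{KMP}.
The motivic cohomology of $P$ in weights $0$ and $1$ vanishes.
For a smooth projective curve $B$ over $\F$, the conjectures of Beilinson and Parshin are known for $C\times C\times B$ \cite{Kahn}.
All codimension two cycles on $P\otimes M(B)$ are numerically trivial, so $\HH^i(P\otimes M(B),\Q(2))=0$ for all $i$.
By localization and passage to the limit over $B$, we get $\HH^i(P_k,\Q(2))=0$.

Thus $P_k$ is a non-zero motive whose Chow groups vanish.
So rational and numerical equivalence agree on $Y_k$. Moreover the weight complex $M(Y_k)$ of $M(X)$ is not a sum of motives $\LL^p$, and hence $M(X)$ is not mixed Tate.

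By \eqref{Gersten}, the map $\HH^3(Y_k,\Q(2))\to\HH^{2,1}(Y_k)$ is surjective.
The source vanishes on the summand $P_k$ and the target vanishes on the summands $\LL^p$, so $\HH^{2,1}(Y_k)=0$.
For $p=1,2$, the space $\HH^{p,0}(\Xan)$ injects into $\HH^{0,p}(\Xan)=0$ \cite[Proposition 3.4.11]{JellThesis}.
Therefore $Y_k$ is tropically pure, and $X$ satisfies Poincar\'e duality by Theorem \ref{components}.
\end{bsp}

\end{document}
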